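\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}

\newcommand\QQ{\mathbb{Q}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ad{\mathbf{A}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\fp{\mathfrak{p}}
\newcommand\yy{\mathbf{y}}
\newcommand\pp{\mathbf{p}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic surfaces with a rational double-six]{Rational points on
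non-singular cubic surfaces with a rational double-six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-singular cubic surface over $\QQ$ is shown to have $O(B^{3/2+\ep})$
rational points of height at most $B$ outside its lines, if it has a rational
double-six with transitive Galois action. The exponent $7/5$ is obtained for
surfaces of Picard rank two with three conjugate skew lines.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $S\subset\PP^3$ be a non-singular cubic surface defined over $\QQ$, and let
$U$ be the complement of its $27$ lines. With $H$ the usual height on
$\PP^3(\QQ)$, put
\[
N_{U,H}(B):=\#\{x\in U(\QQ)\mid H(x)\le B\}.
\]
If $S(\QQ)\neq\emptyset$, Manin's conjecture \cite{fmt} asserts that
$N_{U,H}(B)\sim cB(\log B)^{\varrho-1}$, where $\varrho$ is the rank of
$\Pic(S)$. Not even the exponent of $B$ has been confirmed for any $S$. This
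paper gives new upper bounds for two families of surfaces that have no conic
bundle structure over $\QQ$.

A \emph{double-six} is a set of lines $a_1,\dots,a_6,b_1,\dots,b_6$ on $S$ in
which $a_i$ meets $b_j$ for $i\ne j$, and no other two lines meet. It is
\emph{rational} if it is stable under $\Gal(\Qbar/\QQ)$. The Galois group then
permutes the six pairs $\{a_i,b_i\}$.

\begin{theorem}\label{thm:six}
Suppose that $S$ has a rational double-six whose six pairs are permuted
transitively. Then, for any $\ep>0$,
\[
N_{U,H}(B)\ll_{S,\ep}B^{3/2+\ep}.
\]
\end{theorem}

This covers the blow-up of $\PP^2$ in any closed point of degree six in general
position. It also covers every minimal cubic surface for which
$\Br(S)/\Br(\QQ)$ has even order. Indeed, such a surface has a rational
double-six by work of Swinnerton-Dyer \cite{sd}. The action is transitive,
since a smaller orbit $T$ would give an invariant class
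$\sum_{i\in T}(a_i+b_i)$ that is not proportional to $K_S$.

\begin{theorem}\label{thm:three}
Suppose that $\varrho=2$ and that $S$ contains a Galois-stable set of three
skew lines. Then, for any $\ep>0$,
\[
N_{U,H}(B)\ll_{S,\ep}B^{7/5+\ep}.
\]
\end{theorem}

By the calculation of Picard ranks in \cite{pt}, this applies to
\begin{equation}\label{eq:diag}
x_0^3+ax_1^3+bx_2^3+abx_3^3=0
\end{equation}
whenever neither $a$ nor $b$ is a cube. The three lines are
$x_0+\alpha x_1=x_2+\alpha x_3=0$, for $\alpha^3=a$.

Manin's conjecture is known for many singular del Pezzo surfaces. Examples are
the quartic surface of type $\mathbf{A}_4$ treated by Browning and Derenthal
\cite{bd} and the cubic surface of type $\mathbf{E}_6$ in \cite{bbd}. A recent
preprint of Zhao \cite{zhao} deals with Cayley's cubic, and the present
position is summarised in \cite[\S~1.1]{cdh}. For non-singular cubic surfaces
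with three coplanar rational lines, Heath-Brown \cite{hb1} obtained the
exponent $4/3$ by using their conic bundles. For the surfaces in our theorems,
the best unconditional exponent that we have found in the literature is
Salberger's $12/7$ \cite{sal1}, which holds uniformly for all $S$. Heath-Brown
has two conditional results. One is the exponent $4/3$ for all $S$, under a
hypothesis on ranks of elliptic curves \cite{hb2}. The other is $3/2$ for
diagonal $S$, under hypotheses on Hasse--Weil $L$-functions that include the
Riemann hypothesis \cite{hb3}. For the surfaces \eqref{eq:diag},
Theorem~\ref{thm:three} improves on the latter with no hypothesis at all.

Our theorems fall well short of the conjectured exponent $1$. They are not
uniform in $S$, and the method says nothing about surfaces without a rational
double-six.

As in \cite{bd}, the proof begins by lifting rational points to a torsor given
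by a single equation in small variables. The structure group will be $\PGL_2$
rather than a torus. A double-six exhibits $S$ as a hyperplane section of the
Segre cubic, which is the quotient of $(\PP^1)^6$ by $\PGL_2$. This is
Cremona's hexahedral form, whose arithmetic has been studied by Elsenhans and
Jahnel \cite{ej}. In \S~\ref{sec:torsor} we use it to replace a point of height
$B$ on $S$ by a point on a hypersurface $Y\subset(\PP^1)^6$ of multidegree
$(1,\dots,1)$. In the setting of Theorem~\ref{thm:six}, each of the six
coordinates has height about $B^{1/6}$.

We then apply Heath-Brown's determinant method \cite{hb4} to the fivefold $Y$.
The points in one residue class to a modulus of size $B^{3/10}$ lie on an
auxiliary divisor, and there are about $B^{3/2}$ classes. The main difficulty
is to descend from a divisor to a finite set. The divisor depends on the
residue class and may be very singular there, which prevents a second use of
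the same modulus. In \S~\ref{sec:det} we show that either two neighbouring
moduli give different subvarieties, which can be intersected, or else the
subvariety arises from an independent modulus and so has good reduction.
Comparing neighbouring moduli is an idea that Salberger \cite{sal2} uses on
surfaces. Our version works in any dimension. The descent can be obstructed
only by some very special subvarieties of $Y$. These are classified in
\S~\ref{sec:special}, and the proofs are completed in \S~\ref{sec:main}.

All implied constants may depend on $S$.

\section{The hexahedral torsor}\label{sec:torsor}

We use the following classical facts, for which see \cite[\S~9.4]{dol}. Write
$\yy=(y_1,\dots,y_6)$ for a point of $(\PP^1)^6$, and $[ij]$ for the
determinant of the coordinates of $y_i$ and $y_j$. The $\SL_2$-invariant forms
of multidegree $(1,\dots,1)$ make up a space of dimension $5$, spanned by
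$[12][34][56]$ and its permutations. They define a morphism from the set where
no four $y_i$ coincide onto the Segre cubic $\Sigma\subset\PP^4$. Points with
three equal coordinates are sent to the ten nodes of $\Sigma$. The remaining
points are called \emph{stable}, and they form a $\PGL_2$-torsor over the
non-singular locus of $\Sigma$.

Fix a rational double-six on $S$. The other $15$ lines are denoted by $c_{ij}$,
where $c_{ij}$ meets $a_i,a_j,b_i,b_j$. Two of them meet precisely when their
index sets are disjoint. The Galois group acts on the indices, and we let $L$
be the corresponding \'etale $\QQ$-algebra of degree $6$.

\begin{lemma}\label{lem:embed}
Over $\Qbar$ there is an isomorphism $\iota$ from $S$ onto a hyperplane section
of $\Sigma$ that avoids the nodes. It satisfies $\iota^*\cO(1)=\cO_S(1)$, and
the inverse image of $y_i=y_j$ is $c_{ij}$. Applying an element of the Galois
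group to $\iota$ has the effect of permuting the indices.
\end{lemma}

\begin{proof}
Contract $a_1,\dots,a_6$ to points $P_1,\dots,P_6\in\PP^2$. Given $x\in S$,
take the six lines that join its image in $\PP^2$ to the $P_i$. For $x\in a_i$,
the $i$th line is understood to be the one with direction $x$. These are six
points of a pencil, and the $i$th and $j$th agree exactly when $x\in c_{ij}$.
No three agree, since no three $P_i$ are collinear. We obtain a morphism
$\iota$ to the non-singular locus of $\Sigma$. The invariant $[12][34][56]$
pulls back to an anticanonical section with divisor $c_{12}+c_{34}+c_{56}$,
whence $\iota^*\cO(1)=\cO_S(1)$.

The cross-ratio of $y_i,y_j,y_l,y_m$ defines a conic bundle $S\to\PP^1$, whose
fibres over $0,1,\infty$ are
\begin{equation}\label{eq:fibres}
c_{ij}+c_{lm},\qquad c_{il}+c_{jm},\qquad c_{im}+c_{jl},
\end{equation}
in a fixed order. Hence all cross-ratios, and therefore $\iota$, are determined
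by the labelling of the $c_{ij}$. This gives the last assertion.

The fibres belonging to $\{1,2,3,4\}$ and $\{1,2,3,5\}$ have intersection
number $1$, so $\iota$ is birational onto its image. A base-point-free net in
$|\cO_S(1)|$ would give a map of degree $3$. Thus $\iota$ is given by the
complete linear system, and it embeds $S$ as a cubic surface in a hyperplane of
$\PP^4$. This surface must be the whole hyperplane section of $\Sigma$.
\end{proof}

Let $I$ be the invariant that defines this hyperplane, let
$Y\subset(\PP^1)^6$ be the hypersurface $I=0$, and let $Y^\circ$ be its stable
part. Then $Y^\circ$ is a $\PGL_2$-torsor over $S$. The non-stable locus has
codimension $2$ in $(\PP^1)^6$, so $I$ is irreducible. Since the hyperplane
avoids the nodes, we have the following property.

\begin{lemma}\label{lem:four}
If three coordinates of a point of $Y$ have the same value, then a fourth
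coordinate has that value too.
\end{lemma}

Let $C$ be a non-singular conic over $\QQ$. Then $\Res_{L/\QQ}(C_L)$ is a form
of $(\PP^1)^6$. By Lemma~\ref{lem:embed}, $Y$ descends to a subvariety $Y_C$ of
it, and $Y_C^\circ\to S$ is a torsor under $\Aut(C)$. These are the twists of
the torsor belonging to $C=\PP^1$, so every point of $S(\QQ)$ lifts to one of
them. As $S$ is proper, finitely many $C$ suffice
\cite[Proposition~5.3.2]{sko}, and we consider only these. Fix a finite Galois
extension $k$ of $\QQ$ that splits $L$ and all these conics. Fix also
isomorphisms $C_k\cong\PP^1_k$, defined over $\QQ$ when $C$ has a rational
point. In this way $Y_C(\QQ)$ becomes a subset of $\PP^1(k)^6$. Rationality of
points and subvarieties will always refer to the twisted $\QQ$-structure.

For $K\ge1$, let $a_K=\operatorname{diag}(K,K^{-1})$. We write $H_K$ for the
absolute height on $\PP^1(k)$ formed with the norm
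\[
\|(u,v)\|=\max\{K^{-1}|u|,K|v|\}
\]
at the infinite places, and the maximum norm at the finite places. Then
$H_1(y)\le KH_K(y)$, and $H_K(y)\ge K$ unless $y=(1:0)$. For a multihomogeneous
form $f$ over $k$ of total degree $d$, we define $H_K(f)$ with the dual norms.
Thus at an infinite place, the coefficient of a monomial of degree $e$ in the
variables $u_i$ carries the weight $K^{2e-d}$. If $f$ is not a monomial, then
some $e\ge1$ occurs, and so
\begin{equation}\label{eq:flower}
H_K(f)\ge K^{2-d}.
\end{equation}

\begin{lemma}\label{lem:lift}
Let $x\in S(\QQ)$. There are a conic $C$ and a power of two $K\ge1$, with $K=1$
unless $C=\PP^1$, such that $\gg K^2$ points $\yy\in Y_C^\circ(\QQ)$ above $x$
satisfy
\begin{equation}\label{eq:height}
\prod_{i=1}^6H_K(y_i)\asymp H(x).
\end{equation}
Moreover $H_K(y_i)\asymp H_K(y_j)$ if $i$ and $j$ lie in the same Galois orbit,
and $H_K(y_i)\ge K$ if this orbit has at least three elements.
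\end{lemma}

\begin{proof}
Choose $C$ so that $x$ lifts to $Y_C^\circ$, put $G=\Aut(C)$, and let $\Ad$ be
the ring of adeles. For each place $v$, the quotient
$Y_C^\circ(\QQ_v)/G(\QQ_v)$ is open and closed in the compact space $S(\QQ_v)$.
For almost all $p$, Lang's theorem shows that $Y_C^\circ(\ZZ_p)$ maps onto
$S(\ZZ_p)$. Hence $Y_C^\circ(\Ad)$ is compact modulo $G(\Ad)$.

By reduction theory there is a compact set $\Omega_0\subset G(\Ad)$ such that
$G(\Ad)=\bigcup_KG(\QQ)a_K\Omega_0$. Here $a_K$ acts at the real place, and
only $K=1$ is needed if $G$ is anisotropic. Therefore $x$ has a rational lift
in $a_K\Omega$, for some $K$ and a fixed compact set
$\Omega\subset Y_C^\circ(\Ad)$. When $C=\PP^1$, the translations
$z\mapsto z+n$, for integers $|n|\le K^2$, become bounded after conjugation by
$a_K$. They act freely. After enlarging $\Omega$, we thus have $\gg K^2$ lifts
in $a_K\Omega$.

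Let $I_0,\dots,I_4$ be a basis for the invariants. They are unchanged by $a_K$
and have no common zero on $Y^\circ$. For $\yy\in a_K\Omega$ it follows that
$\max_j|I_j(\yy)|\asymp\prod_i\|y_i\|$ at each place of $k$, with equality
outside a fixed finite set of places. The product formula now gives
\eqref{eq:height}.

Coordinates in the same orbit are conjugate, up to one of finitely many
M\"obius transformations. These transformations are trivial when $C=\PP^1$. In
that case, if one coordinate were $(1:0)$ then so would be all those in its
orbit, which stability forbids for an orbit of size at least three.
\end{proof}

For square-free $r$, we call two points \emph{congruent modulo $r$} if they
have the same reduction at every prime of $k$ dividing $r$. Outside a fixed
finite set of primes $p$, the rational points on a $\QQ$-subvariety of
dimension $j$ and bounded degree fall into $O(p^j)$ classes modulo $p$. If
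$y\ne y'$ are points of $\PP^1(k)$ that are congruent modulo such a prime, then
the product formula, applied to their determinant, yields
\begin{equation}\label{eq:sep}
p\le2H_K(y)H_K(y').
\end{equation}

\section{Special subvarieties}\label{sec:special}

A curve in $(\PP^1)^n$ will be called a \emph{M\"obius curve} if it projects
isomorphically onto every factor. It is described by the bilinear equations
$f_{ij}(y_i,y_j)=0$ of its projections to pairs of factors.

\begin{lemma}\label{lem:product}
Let $Z\subset Y$ be a subvariety that does not lie in any divisor $y_i=y_j$.
Then $Z$ is neither a product of three M\"obius curves in $(\PP^1)^2$, nor a
product of two M\"obius curves in $(\PP^1)^3$.
\end{lemma}

\begin{proof}
In the first case, suppose that the pairs are $\{1,2\}$, $\{3,4\}$, $\{5,6\}$.
For general $z$, the point of $Z$ with $y_1=y_3=y_5=z$ has no other coordinate
equal to $z$. This contradicts Lemma~\ref{lem:four}.

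In the second case write $Z=Z_1\times Z_2$, with triples $\{1,2,3\}$ and
$\{4,5,6\}$. Neither curve has a point with three equal coordinates, as one
sees on pairing it with a general point of the other curve. A M\"obius
transformation has a fixed point, so $Z_1$ has a point with $y_1=y_2=z$ and
$y_3\ne z$. For $j\in\{4,5,6\}$, let $Q_j$ be the point of $Z_2$ with $y_j=z$.
Lemma~\ref{lem:four} shows that each $Q_j$ is equal to one of the others.
Hence $Q_4=Q_5=Q_6$, and this point has three equal coordinates.
\end{proof}

On the other hand, $Y$ does contain M\"obius curves of $(\PP^1)^6$. We need to
know that there are not too many of them.

\begin{lemma}\label{lem:eight}
There are a proper closed subset $S_0\subset S$ and a Galois-stable family
$\cD$ of M\"obius curves, with $\dim\cD\le8$, that have the following property.
Any M\"obius curve in $Y$ through a point of $Y^\circ$ above $S\setminus S_0$
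belongs to $\cD$.
\end{lemma}

\begin{proof}
The variety of M\"obius curves in $Y$ has finitely many irreducible components,
each invariant under $\PGL_2$. Let $\cD$ be the union of those whose curves
sweep out a dense subset of $Y$. The others sweep out an invariant subset that
is not dense, and its stable part lies above a proper closed set $S_0$.

In characteristic zero, an irreducible polynomial of degree at most one in each
variable defines a hypersurface with rational singularities (see \cite{brion},
or \cite{bmw} for this precise statement). Rational Gorenstein singularities
are canonical \cite[Corollary~5.24]{km}, and $-K_Y=\cO(1,\dots,1)$ by
adjunction. Let $\widetilde Y\to Y$ be a resolution, and let $\widetilde Z$ be
the strict transform of a general curve in a component of $\cD$. Then
$-K_{\widetilde Y}\cdot\widetilde Z\le6$. As a general member of a covering
family, $\widetilde Z$ is free \cite[\S~II.3]{kol}. Its deformations therefore
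have dimension $-K_{\widetilde Y}\cdot\widetilde Z+5-3\le8$.
\end{proof}

\section{The determinant method}\label{sec:det}

Fix a small $\tau>0$, and let $\cP$ be the set of primes in
$[B^\tau,2B^\tau]$. Let $n\le6$, and let $K,V,R$ be parameters in $[1,B^2]$.
Throughout this section $\cA$ is a set of points $\yy\in\PP^1(k)^n$ with
$H_K(y_i)\le V$ for all $i$. Let $t$ be the least integer with
$B^{\tau t}\ge RB^\tau$, so that $t\ll1/\tau$.

The degree of a closed subset of $(\PP^1)^n$ is the sum of the degrees of its
components over $\Qbar$, in the Segre embedding. When a variety $Z$ is under
discussion, \emph{bounded} means bounded in terms of $k$, $\tau$ and $\deg Z$.
Implied constants may depend on these data, and $B$ is taken to be large in
terms of them.

We say that an irreducible variety $Z\subset(\PP^1)^n$ of positive dimension is
\emph{tame} if there is a proper closed subset $Z^\flat\subset Z$ of bounded
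degree for which the following holds.
\begin{quote}
For each $\yy\in\cA\cap(Z\setminus Z^\flat)$ there is a positive integer
$\Delta(Z,\yy)\le B^{O(1)}$ with this property: if $r$ is a product of $t$
distinct primes from $\cP$, coprime to $\Delta(Z,\yy)$, then the points of
$\cA\cap Z$ congruent to $\yy$ modulo $r$ lie in a proper closed subset of $Z$
of bounded degree.
\end{quote}

If $\cA\cap Z$ already lies in a proper closed subset of bounded degree, then
$Z$ is trivially tame. In proving tameness we may therefore assume that a form
of any given bounded multidegree vanishes on $Z$ as soon as it vanishes on
$\cA\cap Z$. By Cramer's rule, these forms then have a basis whose coefficients
are integers of $k$ with all conjugates of size $B^{O(1)}$. We call such forms
\emph{small}.

\subsection{Auxiliary forms}

Our principal criterion for tameness comes from a projection onto a
hypersurface. The height of the hypersurface works in our favour, as it does in
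the work of Ellenberg and Venkatesh \cite{ev} and Walsh \cite{walsh}.

\begin{lemma}\label{lem:hyper}
Suppose that the projection of $Z$ to some $\nu\ge2$ of the factors is a
hypersurface $f=0$. Here $f$ is an absolutely irreducible form over $k$, of
multidegree $(d_1,\dots,d_\nu)$ with all $d_i\ge1$, and of total degree $d$. If
\begin{equation}\label{eq:crit}
H_K(f)R^{d/2-1}\gg(V^2/R)^{\nu d/2},
\end{equation}
then $Z$ is tame.
\end{lemma}

\begin{proof}
We may take $f$ to be small. Let $Z^\flat$ be the inverse image of the singular
locus of $f=0$. Given $\yy\notin Z^\flat$, choose integral homogeneous
coordinates for it of size $B^{O(1)}$. Multiply a non-zero partial derivative
of $f$ at $\yy$ by one non-zero coordinate of each $y_i$, and let
$\Delta(Z,\yy)$ be the absolute norm of the product. Let $r$ be as in the
definition of tameness.

Let $m$ be a large integer. Write $E$ and $E'$ for the spaces of forms of
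multidegrees $(m,\dots,m)$ and $(m-d_1,\dots,m-d_\nu)$. Their dimensions are
\[
N=(m+1)^\nu,\qquad N'=\prod_{i=1}^\nu(m-d_i+1),
\]
and $s:=N-N'=dm^{\nu-1}+O(m^{\nu-2})$. It is enough to find a form in
$E\setminus fE'$ that vanishes on the class of $\yy$ in $\cA\cap Z$. Suppose
that there is none. Then there are $s$ points in the class for which the
$s\times N$ matrix $M$ of values of the monomials has kernel exactly $fE'$. We
compute the height of the vector of maximal minors of $M$ in two ways, using
the norms twisted by $a_K$.

First, $a_K$ has determinant $1$ on $E$, so by duality this height equals that
of the Pl\"ucker vector of $fE'$. The Pl\"ucker coordinates are forms of degree
$N'$ in the coefficients of $f$. They are $\SL_2$-equivariant, and over any
field their only common zero is $f=0$. Hence the height is
$\gg_mH_K(f)^{N'}$.

Second, let $\fp$ be a prime of $k$ dividing $r$. After an invertible change of
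variables over $\cO_\fp$ in each factor, we have affine coordinates
$z_1,\dots,z_\nu$ that vanish at $\yy$ and are divisible by $\fp$ at each of
the $s$ points. The polynomial $f$ has no constant term. By the choice of
$\Delta(Z,\yy)$ and Euler's identity, one of its linear terms has a unit
coefficient, say that in $z_1$.

Choose a monomial order that refines the total degree and in which $z_1$ is the
least variable. For each monomial $\mu$ of $E'$, the least term of $f\mu$ is a
unit multiple of $z_1\mu$. Therefore the forms $f\mu$, together with the $s$
monomials of $E$ not of the shape $z_1\mu$, give an $\cO_\fp$-basis of $E$.
Every maximal minor of $M$ is thus an integral multiple of the minor belonging
to these $s$ monomials. It is divisible by $\fp^w$, where $w$ is the sum of
their degrees:
\[
w=\frac{\nu mN}{2}-N'\Big(\frac{\nu m-d}{2}+1\Big)
 =\frac{\nu ms}{2}+N'\Big(\frac d2-1\Big).
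\]
Estimating trivially at the other places, we find that the height is
$\ll_mV^{\nu ms}r^{-w}$.

The two estimates combine to give
\[
H_K(f)r^{d/2-1}\ll_m(V^2/r)^{\nu ms/(2N')}
\le(V^2/r)^{\nu d/2}B^{O(1/m)}.
\]
Since $r\ge RB^\tau$, this contradicts \eqref{eq:crit} for a sufficiently large
bounded $m$.
\end{proof}

For curves we shall also use the familiar argument from \cite{hb4}.

\begin{lemma}\label{lem:curve}
Let $Z\subset(\PP^1)^n$ be an irreducible curve of degree $e$. If
$R^{e/2}\ge(KV)^n$, then $Z$ is tame.
\end{lemma}

\begin{proof}
Let $Z^\flat$ be the singular locus. At any other point $\yy\in\cA\cap Z$ there
are $n-1$ small forms that vanish on $Z$ and have independent differentials.
Define $\Delta(Z,\yy)$ as before, with a non-zero minor of their Jacobian in
place of the partial derivative. For $\fp\mid r$, Hensel's lemma expresses the
coordinates of points in the class of $\yy$ as integral power series in one
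local coordinate, which is divisible by $\fp$.

Choose $s=em+O(1)$ monomials of multidegree $(m,\dots,m)$ that give a basis
modulo the ideal of $Z$. The determinant of their values at $s$ points of the
class is divisible by $\fp^{s(s-1)/2}$. If it is non-zero, the product formula
gives
\[
r^{s(s-1)/2}\ll_m(KV)^{nms},
\]
since $H_1(y_i)\le KV$. This fails for a sufficiently large bounded $m$. Hence
a non-trivial combination of the monomials vanishes on the whole class.
\end{proof}

\subsection{Comparing moduli}

We now show that if tameness holds in every dimension, then the number of
points is controlled by the number of residue classes. For a tuple $\pp$ of
primes in $\cP$, write $[\yy]_\pp$ for the set of points of $\cA$ that are
congruent to $\yy$ modulo each prime of $\pp$.

\begin{lemma}\label{lem:iterate}
Suppose that every irreducible subvariety of $(\PP^1)^n$ of positive dimension
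is tame. Then
\[
\#\cA\ll_\tau\max_{\pp\in\cP^{t+n}}\#\{[\yy]_\pp\mid\yy\in\cA\}.
\]
In particular, if $\cA$ consists of rational points on a $\QQ$-subvariety of
dimension $j$ and degree $O(1)$, then $\#\cA\ll_\tau R^jB^{8j\tau}$.
\end{lemma}

\begin{proof}
We may assume that $\cA$ is not empty. Points of $\cA$ and primes of $\cP$ will
be chosen uniformly and independently at random. We prove the following
assertion by descending induction on $j$, where $u=t+n-j$.
\begin{quote}
To each $\pp\in\cP^u$ and each class $[\yy]_\pp$ one can attach an irreducible
variety $Z(\pp,[\yy]_\pp)$, of dimension at most $j$ and degree $O_\tau(1)$, so
that $\yy\in Z(\pp,[\yy]_\pp)$ with probability $\gg_\tau1$.
\end{quote}
This is trivial for $j=n$. For $j=0$ each class contributes at most one
successful point, and the first bound in the lemma follows. The second is a
consequence of it, because $B^{\tau(t+n)}\le RB^{8\tau}$.

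Two simplifications may be made in the inductive step. It is enough to attach
closed sets of degree $O_\tau(1)$, since we may pass to the component that
contains most points of the class. It is also enough to use fewer primes than
are allowed.

Assume the assertion for some $j\ge1$, with probability at least $c$. Take two
independent tuples $\pp^0,\pp^1\in\cP^u$. For $\omega\in\{0,1\}^u$, let
$\pp^\omega$ be the tuple whose $i$th entry is that of $\pp^{\omega_i}$, and
put $Z_\omega=Z(\pp^\omega,[\yy]_{\pp^\omega})$. Apply the Cauchy--Schwarz
inequality once for each of the $u$ entries. This shows that, with probability
at least $c^{2^u}$, the point $\yy$ lies on all the $Z_\omega$ simultaneously.
Hence one of the following events has probability $\gg_\tau1$.
\begin{enumerate}
\item For a certain pair $\omega,\omega'$ differing in one entry, we have
$Z_\omega\ne Z_{\omega'}$ and $\yy\in Z_\omega\cap Z_{\omega'}$.
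\item All the $Z_\omega$ are equal to one variety $Z$, and $\yy\in Z$.
\end{enumerate}

In case (1), the intersection has dimension less than $j$, and degree
$O_\tau(1)$ by B\'ezout's theorem. It is determined by $u+1$ independent primes
and the class of $\yy$ modulo these primes. This is the assertion for $j-1$.

In case (2), the variety $Z$ is determined by $\pp^1$ and $[\yy]_{\pp^1}$. We
are finished if, with probability $\gg_\tau1$, the event (2) occurs with
$\dim Z<j$ or with $\yy\in Z^\flat$. Otherwise it occurs with probability
$\gg_\tau1$ in such a way that $\Delta(Z,\yy)$ is defined. Now $Z$ is also
equal to $Z(\pp^0,[\yy]_{\pp^0})$, so this integer is a function of $\yy$ and
$\pp^0$ alone. It has $O_\tau(1)$ prime factors in $\cP$. Outside an event of
probability $O_\tau(1/\#\cP)$, the entries of $\pp^1$ are therefore distinct
and coprime to it. Since $u\ge t$, tameness then places $[\yy]_{\pp^1}\cap Z$
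in a proper closed subset of $Z$ of degree $O_\tau(1)$. The existence of such a
subset depends only on $\pp^1$ and $[\yy]_{\pp^1}$. Attaching one to each pair
for which it exists gives the assertion for $j-1$.
\end{proof}

\section{The main argument}\label{sec:main}

\subsection{Six conjugate pairs --- first step}

We begin the proof of Theorem~\ref{thm:six}. The set $S_0$ in
Lemma~\ref{lem:eight} is a finite union of points and curves, so it contributes
$O(B)$ to $N_{U,H}(B)$. Put $V=c_0B^{1/6}$, for a large constant $c_0$. Let
$\cA(C,K)$ be the set of $\yy\in Y_C^\circ(\QQ)$ above $U\setminus S_0$ such
that $H_K(y_i)\le V$ for all $i$. Lemma~\ref{lem:lift} gives
\[
N_{U,H}(B)\ll B+\sum_C\sum_{K\le V}K^{-2}\,\#\cA(C,K),
\]
where $K$ runs over powers of two. As $V^9\asymp B^{3/2}$ and $\tau$ is
arbitrary, it suffices to prove that
\begin{equation}\label{eq:goal}
\#\cA(C,K)\ll_\tau V^9K^2B^{40\tau}.
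\end{equation}

By \eqref{eq:sep}, the points of $\cA(C,K)$ are distinct modulo a suitable
prime $p\asymp V^2$. Hence $\#\cA(C,K)\ll V^{10}$, which establishes
\eqref{eq:goal} when $K>V^{1/2}$. From now on we assume that $K\le V^{1/2}$,
and we set
\[
R:=V^{9/5}K^{2/5},\qquad W:=(V^2/R)^2=V^{2/5}K^{-4/5}.
\]
Call a M\"obius curve in $Y_C$ \emph{exceptional} if it is defined over $\QQ$
and its equations satisfy $H_K(f_{ij})\le W$ for all $i\ne j$. Let $\cA$ be the
set of points of $\cA(C,K)$ that lie on no exceptional curve.

\begin{lemma}\label{lem:general}
We have $\#\cA\ll_\tau V^9K^2B^{40\tau}$.
\end{lemma}

\begin{proof}
Since $R^5=V^9K^2$, Lemma~\ref{lem:iterate} reduces us to showing that every
irreducible $Z\subset(\PP^1)^6$ of positive dimension is tame. This is trivial
if $Z\not\subset Y$, or if $Z$ lies in a divisor $y_i=y_j$. It is also trivial
if $Z$ is not defined over $\QQ$, for its rational points then lie on its
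intersection with a conjugate. We exclude these cases.

By transitivity, no coordinate is constant on $Z$. The six coordinates are
algebraically dependent on $Z$, and any minimal dependent subset has size $\nu$
with $2\le\nu\le6$. The projection of $Z$ to these $\nu$ factors is a
hypersurface $f=0$ as in Lemma~\ref{lem:hyper}, of total degree $d\ge\nu$.

Suppose that $d\ge3$ for some minimal dependent subset. Then
\begin{equation}\label{eq:nine}
9(d-2)\ge\nu d.
\end{equation}
Indeed, this says that $(9-\nu)d\ge18$. For $3\le\nu\le6$ it follows from
$d\ge\nu$, and for $\nu=2$ from $d\ge3$. Our choice of $R$ ensures that
\[
R/K^2\ge(V/K)^{9/5},\qquad V^2/R\le(V/K)^{1/5}.
\]
Using \eqref{eq:flower} and \eqref{eq:nine}, we deduce that
\[
H_K(f)R^{d/2-1}\ge(R/K^2)^{d/2-1}\ge(V/K)^{9(d-2)/10}
\ge(V^2/R)^{\nu d/2}.
\]
Thus $Z$ is tame by Lemma~\ref{lem:hyper}.

In the remaining case, every minimal dependent subset is a pair of coordinates
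related by a M\"obius transformation. The indices then fall into blocks of
mutually related coordinates, and representatives of the different blocks are
algebraically independent. Hence $Z$ is a product of M\"obius curves. The
blocks have equal size by transitivity, and this size exceeds $1$ because
$Z\subset Y$. By Lemma~\ref{lem:product} there is only one block, so $Z$ is a
M\"obius curve. If it is exceptional then it does not meet $\cA$. If not, then
$H_K(f_{ij})>W$ for some pair, which gives \eqref{eq:crit} with $\nu=d=2$.
\end{proof}

\subsection{Six conjugate pairs --- second step}

It remains to count the points on the exceptional curves.

\begin{lemma}\label{lem:exceptional}
The number of points of $\cA(C,K)$ on exceptional curves is $O(V^9K^2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:eight}, only curves in $\cD$ are relevant. The equations
$f_{ij}$ embed $\cD$ in a $\QQ$-form of $(\PP^3)^{15}$, and the exceptional
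curves are rational points of it. They fall into $O(p^8)$ classes modulo a
prime $p$.

Suppose that two different exceptional curves are congruent modulo $p$. For
some pair of indices, their equations $f,f'$ are not proportional, and so their
coefficient vectors have a non-zero $2\times2$ minor. The four coefficients of
a bilinear form have weights $K^2,1,1,K^{-2}$, any two of which have product at
least $K^{-2}$. The product formula therefore gives
\[
p\le2K^2H_K(f)H_K(f')\le2K^2W^2=2V^{4/5}K^{2/5}.
\]
Taking $p$ a little larger than this, we see that there are
$O(V^{32/5}K^{16/5})$ curves.

By \eqref{eq:sep}, each curve contains $O(V^2)$ points of $\cA(C,K)$. The total
number of points is thus
\[
\ll V^{42/5}K^{16/5}\le V^9K^2,
\]
since $K^{6/5}\le V^{3/5}$.
\end{proof}

Lemmas~\ref{lem:general} and \ref{lem:exceptional} give \eqref{eq:goal}, and
Theorem~\ref{thm:six} follows.

\subsection{Three conjugate skew lines}

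We turn to Theorem~\ref{thm:three}. There are $720$ triples of skew lines on
$S$, and the Weyl group permutes them transitively. Each of the $36$
double-sixes provides $20$ triples of the shape $\{c_{ij},c_{il},c_{jl}\}$.
Hence each skew triple has this shape for exactly one double-six. The
double-six belonging to our Galois-stable triple is therefore rational, and we
may take the triple to be $\{c_{12},c_{13},c_{23}\}$.

The triple $\{c_{45},c_{46},c_{56}\}$ is then Galois-stable too. Since
$\varrho=2$, each triple is a single orbit, and contracting either of them
produces a del Pezzo surface of degree $6$ and Picard rank $1$. In particular,
the orbits on the indices are $\{1,2,3\}$ and $\{4,5,6\}$.

We apply Lemma~\ref{lem:lift} and split the heights into dyadic ranges. By the
symmetry between the two triples, it is enough to consider points
$\yy\in Y_C^\circ(\QQ)$ above $U$ such that
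\[
H_K(y_i)\asymp V_1\quad(i\le3),\qquad H_K(y_i)\le V\quad(i\ge4),
\]
where
\begin{equation}\label{eq:ranges}
K\ll V_1\ll V,\qquad V_1V\ll B^{1/3}.
\end{equation}
There are $O((\log B)^3)$ choices of $C,K,V_1,V$. Writing $N_0$ for the number
of points belonging to one choice, our task is to show that
$N_0\ll_\tau K^2B^{7/5+16\tau}$.

By \eqref{eq:sep}, applied with a prime $p\asymp V_1^2$, there are $O(V_1^6)$
possibilities for $(y_1,y_2,y_3)$. Fix one of them, and note that its
coordinates are distinct. Let $f=I(y_1,y_2,y_3,\cdot,\cdot,\cdot)$, and let
$F\subset(\PP^1)^3$ be the surface $f=0$.

\begin{lemma}\label{lem:fibre}
The form $f$ is absolutely irreducible, and $H_K(f)\asymp V_1^3$. Every curve
on $F$ that is defined over $\QQ$ has degree at least $6$.
\end{lemma}

\begin{proof}
The form $f$ is non-zero for every choice of $(y_1,y_2,y_3)$ in
$\PP^1(\Qbar)^3$. Otherwise we could take $y_4=y_5=y_6$ to be a general point,
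contrary to Lemma~\ref{lem:four}. Thus $(y_1,y_2,y_3)\mapsto f$ is a morphism
given by trilinear forms. It is $\SL_2$-equivariant, so
$H_K(f)\asymp H_K(y_1)H_K(y_2)H_K(y_3)$ uniformly in $K$.

A point of $S$ outside $c_{12}\cup c_{13}\cup c_{23}$ has a unique lift with
the given first three coordinates. This defines a rational map from $S$ to $F$
over $\QQ$. Up to M\"obius transformations, its components are the cross-ratios
of $y_1,y_2,y_3,y_j$ for $j=4,5,6$. By \eqref{eq:fibres} these are distinct
conic bundles, each of which has $c_{12},c_{13},c_{23}$ in its fibres. They
therefore descend to the three conic bundles on the sextic del Pezzo surface
$S'$ obtained by contracting these lines. Together they embed $S'$
anticanonically in $(\PP^1)^3$, as a divisor of multidegree $(1,1,1)$. Hence
$F\cong S'$ over $\QQ$.

Finally, $S'$ has Picard rank $1$ and its anticanonical class is primitive. The
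class of any curve defined over $\QQ$ is thus a positive multiple of $-K_{S'}$,
which has degree $6$.
\end{proof}

Let $\cA$ be the set of triples $(y_4,y_5,y_6)$ that occur with our fixed
$(y_1,y_2,y_3)$. We apply the results of \S~\ref{sec:det} with $n=3$ and
\[
R:=\max\{V^{9/5}V_1^{-3/5},\,KV\}.
\]
As before, tameness needs to be checked only for subvarieties of $F$ that are
defined over $\QQ$. For $F$ itself we have $\nu=d=3$, and \eqref{eq:crit} reads
$H_K(f)R^5\gg V^9$. This holds by Lemma~\ref{lem:fibre}. A curve has degree
$e\ge6$, so $R^{e/2}\ge(KV)^3$ and Lemma~\ref{lem:curve} applies.

Lemma~\ref{lem:iterate} now gives $\#\cA\ll_\tau R^2B^{16\tau}$, uniformly in
$(y_1,y_2,y_3)$. Summing over these triples and using \eqref{eq:ranges}, we
obtain
\begin{align*}
N_0&\ll_\tau\big(V_1^{24/5}V^{18/5}+K^2V_1^6V^2\big)B^{16\tau}\\
&\ll K^2\big((V_1V)^{21/5}+(V_1V)^4\big)B^{16\tau}
\ll K^2B^{7/5+16\tau}.
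\end{align*}
This proves Theorem~\ref{thm:three}.

\end{document}
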